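\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{{\mathbb Q}^{alg}}
\newcommand{\NN}{{\cal N}}
\newcommand{\HH}{{\cal H}}
\newcommand{\dd}{{\mathbf d}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\newcommand{\st}[2]{\medskip\noindent{\bf #1} : {\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof}. - }
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nobreak\smallskip}

\title{\it Unlikely intersections in commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\it Abstract}.\,- We intersect a subvariety $X$ of a commutative algebraic group $G$ with the subgroups of $G$. The group may have an additive part, a case which mixed Shimura varieties do not cover. We prove a bounded height theorem for all $G$ and in all dimensions. We deduce that outside its anomalous locus, $X$ has only finitely many points generating an algebraic group with dense torsion and of codimension $>\dim X$. The Zilber-Pink statement is shown to hold for curves in any $G$. Using its recently established semi-abelian case, we also prove it for all $X$ in a class of groups containing the generalized Jacobians of curves with a simple Jacobian. On the other hand, we show that it fails for certain powers of the universal extension of an elliptic curve.

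\tableofcontents

\section{Introduction}

\subsection{Statement of the results and plan of the proofs}

Let $G/\QQ$ be a connected commutative algebraic group. It is an extension of an abelian variety $A$ by the product of a torus $T$ and a vector group $U$. We write $\pi : G\to S=G/U$ for its semi-abelian quotient. Fix the Weil height $h\geq 0$ attached to a projective embedding of $G$. Fix also a basis of $U$, so that each subspace $W$ of $U$ has a height $h(W)$, that of its Pl\"ucker coordinates.

\smallskip
Let $X/\QQ$ be a closed irreducible subvariety of $G$, of positive dimension. For an irreducible $Y\subset G_\C$, let $J_Y$ be the algebraic group generated by $Y-Y$. For $x\in X(\C)$, set
$$\mu(x)=\min\{\dim J_Y-\dim Y \ : \ x\in Y\subset X_\C,\ \dim Y>0\}.$$
Then $\mu(x)\leq\codim X$, and equality holds precisely on the non anomalous locus $X^{oa}$ of Bombieri, Masser and Zannier. This locus is Zariski open by Lemma 1 below. Our main result extends their bounded height conjecture to all commutative groups.

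\st{Theorem 1}{there is a constant $c$ such that for every algebraic subgroup $H/\QQ$ of $G$ and every point $x\in (X\cap H)(\QQ)$ with $\dim H\leq\mu(x)$,
$$h(x)\leq c\,\big(1+h(H\cap U)+\log [H:H^0]\big).$$
In particular, this holds on $X^{oa}\cap H$ as soon as $\codim H\geq\dim X$. The last term can be omitted when $H$ contains $U$.}

In general, neither of the two terms depending on $H$ can be removed (see \S 1.3.(ii)).

\smallskip
Call a connected algebraic subgroup of $G$ {\it special} if its torsion points are Zariski dense in it. A {\it special subvariety} is a torsion translate of such a group, and $G^{[r]}$ denotes the union of the special subvarieties of codimension $\geq r$. For $x\in G(\QQ)$, let $G_x$ be the Zariski closure of $\Z x$. We say that $x$ is {\it regular} if $G_x^0$ is special. When $U=0$, all points are regular.

\st{Theorem 2}{the regular points $x\in X(\QQ)$ with $\dim G_x\leq\mu(x)$ satisfy $h(x)\leq c\log (2[\Q(x):\Q])$ for some constant $c$. Those with $\dim G_x<\mu(x)$ are finite in number. In particular, $X^{oa}\cap G^{[\dim X+1]}$ contains only finitely many regular points.}

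We then turn to the Zilber-Pink statement itself, where neither $X^{oa}$ nor regularity appears.

\st{Theorem 3}{assume that $X$ lies in no proper algebraic subgroup of $G$. Then $X\cap G^{[\dim X+1]}$ is not Zariski dense in $X$ in each of the following cases :

\smallskip
{\rm (a)} $X$ is a curve ;

{\rm (b)} the special subgroups of $G$ cut out only finitely many subspaces on $U$.

\smallskip\noindent
However, there is such an $X$, of dimension $5$, in a special group $G$ of dimension $10$, for which this set is dense.}

Condition (b) holds if $\dim U\leq 1$. It also holds, for arbitrary $T$ and $U$, if $A$ has no repeated isogeny factor (see (F2) below). So it covers the generalized Jacobians, with any modulus, of a curve whose Jacobian is simple. Part (b) uses the Zilber-Pink theorem for semi-abelian varieties, recalled in \S 1.3.(i). Our other results are independent of that theorem. We do not obtain a non-density statement valid for all pairs $(G,X)$ : the case left open is described in Remark 1 of \S 4.4.

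\bigskip
Theorem 1 is proved in \S 2, where a compactness argument reduces it to the positivity of an intersection number (Proposition 1).

\smallskip
This positivity is the heart of the paper, and occupies \S 3. When $U=0$, it is obtained by integrating a semi-positive form and applying Ax's theorem to the kernel of that form. This method is not available here, because the divisor at infinity of a vector extension is nef, but in general has no smooth semi-positive metric. Instead, we apply Ax's theorem on the boundary of the variety, link the boundary components by the Hodge index theorem, and return to the interior by reduction modulo $p$.

\smallskip
Theorem 2 is deduced from Theorem 1 in \S 4 by an $o$-minimal count. Parts (a) and (b) of Theorem 3 are proved in the Appendix, and the counterexample is given in \S 1.2.

\subsection{Special subvarieties and regular points}

Let $K$ be a number field over which $G$, $X$, the characters of $T$ and the endomorphisms of $A$ are defined. We will use the following facts.

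\medskip\noindent
(F1) : since vector groups are uniquely divisible, $\pi$ is bijective on torsion points. For a semi-abelian subvariety $N$ of $S$, the closure $N^\natural$ of the torsion of $\pi^{-1}(N)$ is thus the smallest algebraic subgroup of $G$ mapping onto $N$. The special subgroups of $G$ are the groups $N^\natural$.

\smallskip\noindent
(F2) : a linear form $\lambda$ on $U$ defines an extension of $A$ by $\G_a$, hence a class $e_\lambda\in H^1(A,{\cal O})$. By (F1), $\lambda$ vanishes on $N^\natural\cap U$ if and only if this extension splits over $N$. This means that $e_\lambda$ restricts to $0$ on the image $B$ of $N$ in $A$. In particular, $N^\natural\cap U$ depends only on $B$.

\smallskip\noindent
(F3) : a semi-abelian subvariety of a power of $S$ is determined by its maximal torus and its image in the corresponding power of $A$. So it is defined over $K$, and so are the special subgroups of $G$.

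\medskip
Here is the counterexample of Theorem 3. Let $E/\Q$ be an elliptic curve of rank 1, and let $\tilde E/\Q$ be its universal extension by $\G_a$. Let $C\subset\tilde E$ be the closure of the image of a rational section of $\tilde E\to E$ defined over $\Q$. Take $X=C^5$ in $G=\tilde E^5$. As $X$ dominates $E^5$ and $G$ is special, no proper algebraic subgroup contains $X$. The set $C(\Q)^5$ is dense in $X$. But $\tilde E(\Q)\otimes\Q$ has dimension 2, so the coordinates of a point of $C(\Q)^5$ satisfy three independent relations over $\Z$. The point therefore lies on a special subvariety of codimension $6>\dim X$.

\smallskip
The projections of these coordinates to $E$ satisfy a fourth relation, which need not lift to $\tilde E$. Regularity excludes this behaviour : by (F1), it says that a non-zero multiple of $x$ lies in $N^\natural$, where $N=\pi(G_x^0)$.

\medskip
We will repeatedly use Ax's theorem (\cite{Ax}, Theorem 1) in the following form.

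\st{(Ax)}{let $\Phi$ be a linear map on the Lie algebra of a complex commutative algebraic group. Let $\cal K$ be an irreducible analytic germ in this group on which $\Phi\circ\log$ is constant, and let $Y$ be its Zariski closure. Then $\dim\Phi(\Lie J_Y)\leq\dim Y-\dim{\cal K}$.}

Enlarging $\cal K$ to a full fiber of $\Phi\circ\log$ on $Y$, at a smooth point of maximal rank, we see that $\Phi(T_yY)=\Phi(\Lie J_Y)$ for general $y\in Y$.

\st{Lemma 1}{let $n$ be an integer. Then $\mu(x)<n$ if and only if there is a subspace $\Lambda$ of $\Lie G_\C$ such that the germ at $0$ of $\{v\in\Lambda : x+\exp v\in X\}$ has dimension $r\geq 1$, with $\dim\Lambda-r<n$. The set $\{\mu<n\}$ is Zariski closed in $X$ and defined over $K$.}

\pf If $Y$ realizes $\mu(x)$, take $\Lambda=\Lie J_Y$. The converse is (Ax) for the projection modulo $\Lambda$. Next, a local ring $({\cal O},\mathfrak m)$ has dimension $\geq r$ if and only if ${\cal O}/\mathfrak m^{j+1}$ has length $\geq\binom{j+r}{r}$ for all $j$. For the germ above, each of these conditions bounds the rank of a matrix of invariant derivatives of local equations of $X$. It is therefore closed in $(x,\Lambda)$ and defined over $K$. We conclude by the properness of Grassmannians. \qed

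\subsection{The context}

(i) Our starting point is the paper \cite{BS} of Bertrand and Schmidt, which proves the Zilber-Pink conjecture for the family of all extensions of a CM elliptic curve by $\G_m$. The multiplicative theory has since been completed. Curves were treated by Habegger and Pila \cite{HP} in abelian varieties, and by Barroero, K\"uhne and Schmidt \cite{BKS} in semi-abelian ones. Subvarieties of any dimension of abelian varieties are treated in \cite{OAI}. As reported in \cite{DO}, \S 1, a proof for all mixed Shimura varieties has now been announced by Alp\"oge (with an anonymous collaborator and Claude), and one has been published by OpenAI. By \cite{GH}, Theorem 7.12, this yields :

\st{(ZP)}{let $Y$ be an irreducible subvariety of a semi-abelian variety $S$ over $\QQ$, contained in no proper algebraic subgroup. Then $Y\cap S^{[\dim Y+1]}$ is not Zariski dense in $Y$.}

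We take (ZP) as known in \S 5.2, and use it nowhere else. As Gu and Huang point out in \cite{GH}, \S 1.3, additive parts lie outside the framework of mixed Shimura varieties, although they occur in the generalized Jacobians attached to Pell equations and to elementary integration.

\medskip
(ii) For $U=0$, Theorem 1 is the bounded height conjecture of \cite{BMZ}. It was proved by Habegger for tori and abelian varieties \cite{Ha} (see also R\'emond \cite{Re}), and by K\"uhne \cite{Ku} for semi-abelian varieties. The combination of compactness, Siu's inequality and Ax's theorem comes from these works. Both new terms are necessary. A parabola in $\G_a^2$ meets the line of slope $r$ at $(r,r^2)$, which accounts for $h(H\cap U)$. For $X=G=\tilde E$, the torsion points have unbounded height (see \cite{Co}), so the number of components of $H$ must appear.

\medskip
(iii) For $U\neq 0$, the earlier results known to us concern torsion points or finitely generated groups, rather than varying subgroups of positive dimension. See Hindry's Manin-Mumford theorem \cite{Hi}, and \cite{CMZ}, \cite{Sc}, \cite{GHSZ}.

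\medskip
(iv) Theorem 2 does not follow from (ZP) by projection. Let $G$ be the universal extension of $A$, and let $X$ be generically finite over its image in $A$. If $B$ has codimension $r$ in $A$, then $B^\natural$ has codimension $2r$ in $G$. Throughout the range $\frac12\dim X<r\leq\dim X$, the intersection is unlikely in $G$, while its projection to $A$ is a likely one.

\medskip
(v) Several other ideas are borrowed. In \S 3.3 we adapt Zariski's lemma on the fibers of a surface, and the displacement rule of Fulton and Sturmfels \cite{FS}. Section 4 follows the Pila-Zannier strategy, in the form given in \cite{HP} and \cite{BS}. The use of a difference equation for torsion points in \S 5.2 goes back to Hrushovski \cite{Hr}.

\section{Proof of Theorem 1}

\subsection{Three kinds of divisors}

Let $Z\subset G_\C$ be irreducible, of dimension $e\geq 1$. A {\it model} of $Z$ is a smooth projective variety birational to $Z$. We use the same letter for a divisor class and for its inverse image on any model on which the relevant map is a morphism. The following classes are nef.

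\smallskip
- The nef classes $L\in NS(A)\otimes\R$. We view them as semi-positive hermitian forms on $\Lie A$.

\smallskip
- A character $\chi$ of $T$ defines an extension $S_\chi$ of $A$ by $\G_m$, which is compactified by a $\PP^1$-bundle $\overline S_\chi$. Its two boundary divisors $(0)$ and $(\infty)$ are disjoint and numerically equivalent. So $M_\chi=(0)+(\infty)$ is nef, and $M_\chi^2\equiv 0$. We set $M_{\chi/n}=M_\chi/n$.

\smallskip
- For a subspace $W$ of $U_\C$, the group $V_W=G_\C/(T\times W)$ is an affine bundle over $A$. Let $\overline V_W$ be its projective completion, and let $D_W\simeq A\times\PP(U/W)$ be its divisor at infinity. The restriction of ${\cal O}(D_W)$ to $D_W$ comes from ${\cal O}(1)$ on $\PP(U/W)$, so $D_W$ is nef. If $W=U$, then $D_W=0$.

\medskip
Fix a basis $(\epsilon_i)$ of the character group $X^*(T)$, and set $M=\sum M_{\epsilon_i}$. For a prime divisor $E$ on a model, let $\chi(E)$ be the multiplicity of $E$ in $(0)-(\infty)$. It is linear in $\chi$, and $M_\chi=\sum|\chi(E)|E$. Hence
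\begin{equation}\label{lip}
M_{\chi+\chi'}\leq M_\chi+M_{\chi'}\ ,\qquad M_\chi\leq\|\chi\|\,M .
\end{equation}
Intersection numbers with nef classes are monotone. So all intersection numbers involving the $M_\chi$ extend by continuity to $\chi\in X^*(T)\otimes\R$, and we use them freely for such $\chi$.

\smallskip
A {\it datum} is a family $\dd=(W,L,\chi_1,\dots,\chi_s)$, with $L$ nef and $\chi_j\in X^*(T)\otimes\R$. We set
$$\NN=D_W+L+\sum_jM_{\chi_j}\ ,\qquad\vol(Z)=\NN^e,$$
$$\dim\dd=\dim W+\dim\ker L+\dim T-{\rm rank}(\chi_1,\dots,\chi_s).$$

\st{Lemma 2}{let $\HH$ be a nef class on a model of $Z$.

{\rm (i)} If $\vol(Z)>0$, there is a rational $c_0>0$ such that $\NN'-c_0\HH$ is big for all data $(W,L',\chi'_j)$ close enough to $\dd$ with rational $\chi'_j$.

{\rm (ii)} Let $\gamma$ be a product of $e-1$ classes of the three kinds above. If $\gamma\cdot\HH>0$ and $\gamma\cdot\NN=0$, then $\vol(Z)=0$.}

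\pf By Siu's inequality (\cite{La}, Theorem 2.2.15), $\NN'-c_0\HH$ is big when $\NN'^e>e\,c_0\,\NN'^{e-1}\cdot\HH$. So (i) follows by continuity. In the limit, (i) gives $\gamma\cdot\NN\geq c_0\,\gamma\cdot\HH$, whence (ii). \qed

\medskip
The following statement is proved in \S 3. No compatibility between $W$, $L$ and the $\chi_j$ is assumed, and none will be available when we apply it.

\st{Proposition 1}{let $Z\subset X_\C$ be irreducible, of positive dimension. If $\vol(Z)=0$, then $\mu<\dim\dd$ on $Z$.}

\subsection{The height argument}

A sequence of points of an irreducible variety is {\it generic} if it eventually leaves every proper closed subset. Any sequence has a subsequence which is generic in some irreducible subvariety.

\step{2.2.1. Heights on a subgroup}

Let $H$ be an algebraic subgroup of $G$, and let $x\in H(\QQ)$. The N\'eron-Tate height $\hat h_L(x)$ vanishes if $L$ is trivial on the image of $H^0$ in $A$.

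\smallskip
Since $[n]^*M_\chi=nM_\chi$, there is a canonical height $\hat h_\chi(x)=\lim h_{M_\chi}(nx)/n$. By (\ref{lip}), it is subadditive in $\chi$, and $\hat h_\chi(x)\ll\|\chi\|(1+h(x))$. It vanishes at $x$ if $\chi$ is trivial on $(T\cap H)^0$, since the image of $H$ in $S_\chi$ is then complete.

\smallskip
As $W$ runs through a Grassmannian $Gr$ of $U$, the $\overline V_W$ form a projective bundle over $Gr\times A$. Let $h_D(W,x)$ be a Weil height attached to its divisor at infinity.

\st{Lemma 3}{we have $h_D(H\cap U,x)\leq\log[H:H^0]+O(1)$, uniformly in $H$ and $x\in H(\QQ)$.}

\pf We may assume that $T=0$. Choose sections $s_i$ of $G\to A$ over finitely many affine open sets $A_i$ covering $A$. For each absolute value $v$ of $\QQ$, partition $A(\QQ)$ into subsets $A_{i,v}\subset A_i$, so that each family $(A_{i,v})_v$ is bounded in $A_i$ in the sense of \cite{BG}, \S 2.6. For $x$ above $a\in A_{i,v}$, set $u_v(x)=x-s_i(a)\in U$. The functions $s_i(a)+s_j(b)-s_l(a+b)$ are regular, so
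$$\|u_v(x+y)-u_v(x)-u_v(y)\|_v\leq C_v .$$
Here $C_v\geq 1$ depends only on the place of $\Q$ below $v$, and equals 1 for almost all of them. Let $W=H\cap U$, and let $\nu_v(x)$ be the $v$-adic distance from $u_v(x)$ to $W$. Quotient norms define a metric on the universal quotient bundle of $Gr$. So the functions $\log^+\nu_v$ are local heights for $h_D$, uniformly in $W$.

\smallskip
The image of $H$ in $V_W$ meets $U/W$ trivially, so it is complete. Hence $\nu_v$ is bounded on $H(\QQ)$. If $v$ is archimedean, then $\nu_v(x)\leq C_v+\nu_v(nx)/n$ for all $n$, so $\nu_v(x)\leq C_v$. If $v$ divides $p$, write $y\in H^0$ as $p^jy'$ with $y'\in H^0$. Then $\nu_v(y)\leq\max(C_v,|p|_v^j\,\nu_v(y'))$, so $\nu_v\leq C_v$ on $H^0$. With $m=[H:H^0]$, this gives $|m|_v\,\nu_v(x)\leq C_v$. Summing over the places proves the lemma. \qed

\step{2.2.2. Passing to the limit}

Suppose that Theorem 1 fails. There are then points $x_n\in X\cap H_n$, with $\dim H_n\leq\mu(x_n)$, such that for $W_n=H_n\cap U$,
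$$1+h(W_n)+\max\big(0,h_D(W_n,x_n)\big)=o(h(x_n)).$$
This follows from Lemma 3, or from $D_U=0$ for the last assertion of the theorem. Let $B_n$ be the image of $H^0_n$ in $A$. We may assume that $W_n$, $B_n$ and $T\cap H_n$ have constant dimensions.

\smallskip
Fix an ample class $L_0$ on $A$. Let $L_n$ be its inverse image under the orthogonal projector in $End(A)\otimes\Q$ with kernel $\Lie B_n$. After extraction, these projectors converge, and $L_n$ tends to a nef class $L$ of the same rank. Similarly, we can choose bases $(\chi_{j,n})_j$ of the space of rational characters trivial on $(T\cap H_n)^0$ which tend to an orthonormal family $(\chi_j)$.

\smallskip
We take no such limit for the $W_n$. Instead, we arrange that $(W_n,x_n)$ is generic in an irreducible variety ${\cal Z}\subset Gr\times X$. Let $W\in Gr(\C)$ be a generic point over $\QQ$ of the image of $\cal Z$. Let $Z\subset X_\C$ be any component of the fiber of $\cal Z$ above $W$. The datum $\dd=(W,L,\chi_j)$ satisfies $\dim\dd=\dim H_n$.

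\smallskip
{\it If $\dim Z>0$, then $\vol(Z)>0$.} Otherwise, Proposition 1 shows that $Z$ lies in $\{\mu<\dim\dd\}$. By Lemma 1 this set is closed and defined over $\QQ$, so it contains the projection of $\cal Z$, and hence the points $x_n$. This is a contradiction, and it is our only use of the hypothesis $\dim H_n\leq\mu(x_n)$.

\step{2.2.3. Conclusion}

Let $\HH$ be the hyperplane class defining $h$, and let $c_0$ be given by Lemma 2 (take $c_0=1$ if $\dim Z=0$). Given a small $\eta>0$, choose rational $L',\chi_j'$ within $\eta$ of $L,\chi_j$, with $L'$ nef. A multiple of $\NN'-c_0\HH$ then has a non-zero section on the generic fiber over $Gr$ of a suitable model of $\cal Z$. After adding an ample class from $Gr$, it becomes effective on the model itself. By genericity, for almost all $n$,
$$c_0\,h(x_n)\leq h_D(W_n,x_n)+\hat h_{L'}(x_n)+\sum_j\hat h_{\chi'_j}(x_n)+O_\eta(1+h(W_n)).$$
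By 2.2.1, $\hat h_{L'}(x_n)=\hat h_{L'-L_n}(x_n)$ and $\hat h_{\chi'_j}(x_n)\leq\hat h_{\chi'_j-\chi_{j,n}}(x_n)$. For large $n$, the sum of these terms is at most $c_1\eta\,h(x_n)$, with $c_1$ independent of $\eta$. The other terms are $o(h(x_n))$. Hence $c_0\leq c_1\eta$, which is absurd for small $\eta$. This reduces Theorem 1 to Proposition 1. \qed

\section{Subvarieties of volume zero}

We prove Proposition 1 by induction on $e=\dim Z$. Since $\{\mu<\dim\dd\}$ is closed, we are done whenever a dense subset of $Z$ is covered by subvarieties of volume $0$ and of dimension between $1$ and $e-1$.

\smallskip
Write $D=D_W$. Choose a model $\tilde Z$ which maps to $\overline V_W$ and to the $\overline S_{\epsilon_i}$. We require it to contain an open subset $Z^0$ of $Z$ whose complement is a simple normal crossings divisor, with all intersections of components connected. Fix a very ample class $\HH$ on $\tilde Z$. Let $k$ be the largest integer such that $D^k\cdot\HH^{e-k}>0$. As $\vol(Z)=0$, we have $k<e$.

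\subsection{Reduction modulo $p$}

\st{Lemma 4}{assume that $\pi(Z)$ lies in a translate of a semi-abelian subvariety $N$ of $S$. There is a subspace $\Lambda$ of $\Lie G_\C$, of dimension $\dim N+\dim W$, such that $\dim(T_xZ\cap\Lambda)\geq e-k$ for all $x\in Z^0$.}

\pf Translations preserve $D$, so we may assume that $Z\subset G'=\pi^{-1}(N)$. Let $B$ and $V$ be the images of $G'$ in $A$ and in $V_W$. Spread everything out over a finitely generated ring $R\subset\C$, in such a way that $\tilde Z$ and the map $G'\to V$ stay smooth. The subspaces $\Lambda$ with the required property form a closed subset of a Grassmannian over $R$. It therefore suffices to find one above each closed point of ${\rm Spec}\,R$. So we work over an algebraically closed field of characteristic $p$. The integer $k$ is unchanged, and $D$ is still nef.

\smallskip
Multiplication by $p$ kills $U/W$. Hence $B'=pV$ is an abelian subvariety of $V$ isogenous to $B$, and $V/B'$ is affine. The coordinates of the map $g:Z\to V/B'$ have poles only along $D$. So on a blow-up of $\tilde Z$, the class $mD-g^*{\cal O}(1)$ is effective for some $m$. Since $D^{k+1}\cdot\HH^{e-k-1}=0$, the image of $g$ has dimension $\leq k$. Therefore $dg$ has rank $\leq k$ on $Z^0$. We take for $\Lambda$ the inverse image of $\Lie B'$ in $\Lie G'$. \qed

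\medskip
Our task is now to show that $e-k$ is large enough for Lemma 1 to apply.

\subsection{Leading terms at infinity}

Let $\Omega$ be the period lattice of $G$. We have a decomposition, compatible with algebraic subgroups,
\begin{equation}\label{dec}
\Lie G(\C)=\Omega_\R\oplus(X_*(T)\otimes\R)\oplus U(\C).
\end{equation}
Projecting to the second factor attaches to each $\chi$ a homomorphism $\lambda_\chi:G(\C)\to\R$ which extends $\log|\chi|$. It is the real part of a complex linear form $\ell_\chi$ on $\Lie S$. Projecting to the third factor gives a homomorphism $u:G(\C)\to U/W$. We write $u\circ\exp=w+\xi$, where $w$ is linear, and $\xi$ is antilinear and factors through $\Lie A$. Write $L=|\varphi|^2$ for a linear map $\varphi$ on $\Lie A$, and set
$$\Phi=(\varphi,\ell_{\chi_1},\dots,\ell_{\chi_s})\ \hbox{ on }\Lie S,\qquad\hbox{so that }\ \dim\dd=\dim W+\dim\ker\Phi .$$
We also view $w$ and $\Phi$ as multivalued holomorphic functions on $Z^0$.

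\medskip
Let $\Delta$ be the cone complex of the boundary of $\tilde Z$. It has a coordinate cone $\sigma=\R_{\geq0}^n$ for each non-empty intersection $E_\sigma=E_1\cap\dots\cap E_n$ of boundary components. Projective regular subdivisions of $\Delta$ give new models of the same type. A rational piecewise linear function $\theta$ on $\Delta$ defines a $\Q$-divisor $[\theta]=\sum\theta(E)E$ on any such model for which $\theta$ is linear on the cones. Thus $D=[d]$ for a linear function $d\geq 0$, while $[\chi]\equiv 0$ and $M_\chi=[\,|\chi|\,]$.

\smallskip
Let $\sigma$ be a cone on which $d\neq0$. Near a point of $E_\sigma$ lying on no other boundary component, take coordinates $(t_1,\dots,t_n,y)$ with $E_i=\{t_i=0\}$. Trivializing $V_W$ and $S$ locally over $A$, we find
\begin{equation}\label{loc}
w=t^{-d}f(t,y),\qquad u=w+O(1),\qquad\Phi=\sum_iv_i\log t_i+g(t,y).
\end{equation}
Here $t^{-d}=\prod t_i^{-d(E_i)}$ and $v_i=(0,\chi_1(E_i),\dots,\chi_s(E_i))$. The maps $f$ and $g$ are holomorphic, and $f$ does not vanish.

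\smallskip
Let $Z_\sigma$ be the $\G_m^n$-torsor over the open stratum of $E_\sigma$ defined by the normal bundles of the $E_i$. It is irreducible, of dimension $e$. Taking the leading terms of the fiber coordinates over $A$ gives an algebraic morphism $Z_\sigma\to(U/W)\times S$. Its composition with $(id,\Phi)$ is the multivalued map
$$\Psi_\sigma=\Big(t^{-d}f(0,y)\ ,\ \sum_iv_i\log t_i+g(0,y)\Big),$$
whose differential is algebraic.

\st{Lemma 5}{the map $\Phi$ has rank $<e$ on $Z^0$, and each $\Psi_\sigma$ has rank $<e$ on $Z_\sigma$.}

\pf Let $R\geq1$ be a real number and set $\rho=R^2+|u|^2$. On a tangent vector where $w$ and $\xi$ take the values $a$ and $b$, the Levi form of $\log\rho$ is at least
$$\frac{|a|^2+|b|^2}{\rho}-\frac{|u|^2(|a|+|b|)^2}{\rho^2}\ \geq\ \frac{R^2|a|^2}{2\rho^2}-\frac{2|b|^2}{R^2}.$$
Replace the $\chi_j$ by nearby rational $\chi_j'$, and let the $r_j$ be real numbers. Let $\omega_L$ and $\omega_{L_0}$ be the invariant forms representing $L$ and $L_0$. For a suitable constant $C$, the form
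$$\omega=\frac i\pi\partial\bar\partial\Big(\frac12\log\rho+\sum_j\log\cosh(\lambda_{\chi'_j}+r_j)\Big)+\omega_L+CR^{-2}\omega_{L_0}$$
then satisfies
$$\omega\ \gg\ \frac{R^2|dw|^2}{\rho^2}+\sum_j\frac{|d\ell_{\chi'_j}|^2}{\cosh^2(\lambda_{\chi'_j}+r_j)}+|d\varphi|^2 ,$$
with an absolute implied constant. On a suitable model, $\omega$ is a semi-positive representative of $\NN'+CR^{-2}L_0$ with bounded potentials. So by Bedford-Taylor theory, $\int_{Z^0}\omega^e=(\NN'+CR^{-2}L_0)^e$. As $R\to\infty$ and then $\chi'_j\to\chi_j$, this tends to $\vol(Z)=0$.

\smallskip
If $\Phi$ had rank $e$ at a point, the choice $r_j=0$ would give a fixed positive lower bound for the integral near this point. This is impossible.

\smallskip
Suppose next that $\Psi_\sigma$ has rank $e$ at a point. Choose $p$ in the interior of $\sigma$ with $d(p)=1$, and put $t_i=R^{-p_i}t'_i$ and $r_j=\chi'_j(p)\log R$. Let $(t',y)$ vary in a small ball around the given point. By (\ref{loc}), $u/R$ and the $\lambda_{\chi'_j}+r_j$ stay uniformly bounded. Moreover, $(dw/R,d\varphi,d\ell_{\chi'_j})$ tends to $d\Psi_\sigma$ in the double limit. So the integral over this ball stays bounded below, which is again impossible. \qed

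\medskip
This settles the case $k=0$. Indeed, the closure of the image of $Z$ in $V_W$ is then complete, so it lies in a translate of an abelian subvariety. Hence $Z$ lies in a translate of an algebraic subgroup $G'$ with $G'\cap U=W$. The kernel $\Lambda$ of $\Phi$ on $\Lie G'$ has dimension $\leq\dim\dd$. By Lemma 5, it meets each tangent space of $Z^0$ non trivially. So Lemma 1 applies at a general point of $Z$. {\it From now on, $k\geq1$.}

\subsection{A graph at infinity}

Expanding $D^{k+1}\cdot\HH^{e-k-1}=0$ along the components of $D$, we see that the support of $D$ has an image of dimension $\leq k-1$ in $\PP(U/W)$. Hence, on any model,
\begin{equation}\label{van}
D^k\cdot E\equiv0\quad\hbox{for each component $E$ of $D$.}
\end{equation}
Consider the products $\gamma=D^k\cdot L^l\cdot\prod_{j\in I}M_{\chi_j}$ which have positive degree with respect to $\HH$. Choose one for which $\nu=k+l+|I|$ is maximal. Since $\vol(Z)=0$, we have $\nu\leq e-1$. By maximality and Lemma 2.(ii), the very general linear sections of $\tilde Z$ of dimension $\nu+1$ have volume $0$. If $\nu<e-1$, the induction applies. So we assume that
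$$k+l+|I|=e-1,\qquad\gamma\cdot\HH>0,\qquad\gamma\cdot\NN=0 .$$
We set $P=D^{k-1}\cdot L^l$.

\step{3.3.1. A quadratic form}

Choose $a\in\R^I$ such that the set
$$\Pi=\{p\in\Delta\ :\ d(p)=1,\ \chi_j(p)=a_j\hbox{ for }j\in I\}$$
meets no rational cone of dimension $\leq|I|$. Almost every $a$ will do. On the span of any rational cone $\sigma$ meeting $\Pi$, the map $(d,\chi_I)$ is then onto $\R^{|I|+1}$, and $\Pi$ meets the relative interior of $\sigma$. If $\dim\sigma=|I|+1$, then $\sigma\cap\Pi$ is a single point $p_\sigma$, and we set $c_\sigma=2^{|I|}\,|\det(d,\chi_I)_{|\sigma}|>0$.

\smallskip
Put $\psi_j=\chi_j-a_jd$ and $N_j=[\,|\psi_j|\,]+CD$, where $C>\max|a_j|$ is an integer. For rational $\chi_j$ and $a_j$, the divisor $N_j$ is nef. Indeed, it exceeds the two nef divisors $\pm[\psi_j]+CD$ by effective divisors with disjoint supports. As in \S 2.1, we can then define by continuity
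$$q(x,y)=x\cdot y\cdot P\cdot\prod_{j\in I}N_j$$
for divisor classes $x,y$ on any model. By the Hodge index theorem, $q$ has at most one positive eigenvalue. Since $N_j-M_{\chi_j}$ is supported on $D$, (\ref{van}) gives $q(D,y)=\gamma\cdot y$.

\st{Lemma 6}{let $[b]$ be a divisor on $\tilde Z$ supported on $D$, and let $y$ be a divisor class on $\tilde Z$. Then
$$q([b],y)=\sum_\sigma c_\sigma\,b(p_\sigma)\ E_\sigma\cdot P\cdot y,$$
where $\sigma$ runs through the cones of $\Delta$ of dimension $|I|+1$ which meet $\Pi$.}

\pf Assume first that the $\chi_j$ and $a_j$ are rational, and only that $\Pi$ misses the cones of $\Delta$ of dimension $\leq|I|$. Subdivide $\Delta$ so that the $\psi_j$ have constant sign on each cone, and expand $[b]$ along the divisors $E_\rho$ of the new rays $\rho$. Only rays with $d(\rho)>0$ occur. By (\ref{van}), both $D$ and $[\psi_j]$ have zero product with $E_\rho\cdot P$.

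\smallskip
If $\psi_j(\rho)\neq0$ for some $j$, then $|\psi_j|=\pm\psi_j$ on all the cones containing $\rho$, so $E_\rho$ contributes $0$. Otherwise $\rho$ meets $\Pi$, in the interior of a cone $\sigma$ of $\Delta$ of dimension $\geq|I|+1$. On $E_\rho$, the class $P\cdot y$ has degree $e-1-|I|$ and comes from $E_\sigma$. So it vanishes unless $\dim\sigma=|I|+1$. In that case, the general fiber of $E_\rho\to E_\sigma$ is a complete toric variety with lattice $\Z^{|I|+1}/\Z\rho$. On this fiber, $\prod[\,|\psi_j|\,]$ has degree $2^{|I|}|\det(\psi_j)|=c_\sigma/d(\rho)$. This proves the formula.

\smallskip
In general, we pass to the limit from such rational data. The values $b(p_\sigma)$ stay bounded, since $|b|\ll d$. So the cones on which $\det(d,\chi_I)$ vanishes contribute $0$ in the limit. For the other cones, the condition of meeting $\Pi$ is stable under small perturbations, by the choice of $a$. \qed

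\step{3.3.2. One component of the graph suffices}

Call a cone $\sigma$ {\it active} if it meets $\Pi$ and $E_\sigma\cdot P\not\equiv0$. On $E_\sigma$, the class $P$ is represented by the semi-positive form $\omega_{FS}^{k-1}\wedge\omega_L^l$, where $\omega_{FS}$ comes from $\PP(U/W)$. The second condition says that this form is not identically zero. It forces $\dim E_\sigma\geq k-1+l$, so active cones have dimension $|I|+1$ or $|I|+2$. A face of an active cone is active if it meets $\Pi$.

\smallskip
The union $\Gamma$ of the sets $\sigma\cap\Pi$, for active $\sigma$, is therefore a finite graph, whose edges may be half-lines. We also refer to the active cones as its vertices and edges. The set $\Gamma$ does not change when $\Delta$ is subdivided, since a new stratum maps onto the corresponding old one. By Lemma 6 and the inequality $q(D,\HH)>0$, it is not empty. Fix a connected component $\Gamma_0$ of $\Gamma$.

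\st{Lemma 7}{{\rm (i)} there is a number $\kappa>0$ such that $\sum_\sigma c_\sigma\,E_\sigma\cdot P\cdot y=\kappa\ \gamma\cdot y$ for all $y$, the sum being over the vertices of $\Gamma_0$.

{\rm (ii)} If a rational piecewise linear function $\theta\geq0$ vanishes on $\Gamma_0$, then $\gamma\cdot[\theta]=0$.}

\pf For an active cone $\sigma$ of $\Gamma_0$, let $\delta_\sigma$ be the sum of the coordinates of $\Delta$ which do not belong to $\sigma$. If $\sigma'$ is an active cone of another component, then $\delta_\sigma$ is positive on the polyhedron $\sigma'\cap\Pi$, and so is bounded below there. For a large integer $C'$, the function $b=\max(0,\,d-C'\min_\sigma\delta_\sigma)$ thus equals $1$ on $\Gamma_0$ and $0$ on $\Gamma\setminus\Gamma_0$. Moreover, $0\leq b\leq d$.

\smallskip
Let $\theta$ be as in (ii), and subdivide so that $b$ and $\theta$ are linear on the cones. By Lemma 6, $q([b],y)$ is the sum in (i). For $y$ coming from the original model, this sum is unchanged by the subdivision. Indeed, a new vertex inside an old edge contributes $0$ for dimension reasons, and a new vertex inside an old vertex has the same determinant and a birational stratum.

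\smallskip
The function $\theta$ vanishes identically on each active cone of $\Gamma_0$, as it is non-negative and vanishes at an interior point. Let $\sigma$ be a vertex of $\Gamma_0$. A component of $[\theta]$ then does not contain $E_\sigma$, and it can meet $E_\sigma$ only along a stratum $E_\tau$ with $\tau$ inactive. Hence $q([b],[\theta])=0$.

\smallskip
Take $\theta=d-b$. Together with (\ref{van}), this gives $q([b],[b])=q([b],D)=q(D,D)=0$. Let $\kappa=q([b],\HH)/q(D,\HH)>0$. The class $[b]-\kappa D$ is isotropic, and is orthogonal to $D+\HH$, which has positive square. Since $q$ has only one positive eigenvalue, $[b]-\kappa D$ lies in the kernel of $q$, on every model. Both assertions follow. \qed

\step{3.3.3. Ax's theorem along the graph}

\st{Lemma 8}{there is a semi-abelian subvariety $N$ of $S$ with the following properties.

{\rm (i)} $k+\dim\Phi(\Lie N)\leq e-1$.

{\rm (ii)} Let $B$ be the image of $N$ in $A$, and let $L_N$ be the inverse image of an ample class on $A/B$. Then $\gamma\cdot L_N=0$. Moreover, $\gamma\cdot M_\chi=0$ for each character $\chi$ trivial on $T\cap N$.}

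\pf Let $\sigma$ be active. Let $\Psi'_\sigma$ be the part $(w,\varphi,(\ell_{\chi_j})_{j\in I})$ of $\Psi_\sigma$. The image of $w$ in $\PP(U/W)$ and the map $\varphi$ factor through $E_\sigma$, where together they have rank $\geq k-1+l$. On the torus fibers of $Z_\sigma$, the map $\Psi'_\sigma$ has the same rank $|I|+1$ as $(d,\chi_I)$. So $\Psi_\sigma'$ has generic rank $\geq e-1$. By Lemma 5, both $\Psi'_\sigma$ and $\Psi_\sigma$ have generic rank exactly $e-1$. They thus define the same foliation by curves on a dense open subset of $Z_\sigma$. Note also that $w$ has generic rank $k$.

\smallskip
Let $F_\sigma$ be the space of vectors $v$ such that $(0,v)$ lies in the image of $d\Psi_\sigma$ at all points of this open set. As $d\Psi_\sigma$ is algebraic, it is enough to test this on a small ball.

\smallskip
Consider the leaf through a point $z$, and its Zariski closure $Y$ in $Z_\sigma$. The function $w$ is constant on $Y$. Let $N_z$ be the group generated by the differences of points in the image of $Y$ in $S$. By (Ax), the image of $d\Psi_\sigma$ contains $0\times\Phi(\Lie N_z)$ at the general point of $Y$, hence at $z$. Now $S$ has only countably many semi-abelian subvarieties. So there is one of them, say $N_\sigma$, such that {\it the images in $S$ of all the leaves are tangent to $\Lie N_\sigma$, and $\Phi(\Lie N_\sigma)\subset F_\sigma$.}

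\smallskip
We claim that {\it $F_\sigma=F_\tau$ if $\sigma$ is a vertex of an edge $\tau$.} Use (\ref{loc}) at a general point of $E_\tau$, with coordinates $t_1,\dots,t_n$ for $\sigma$ and one more coordinate $t_0$. Let $p=(1,p_1,\dots,p_n)$ be the direction of the edge, so that $d(p)=0$ and $\chi_I(p)=0$. The flow $t_i\mapsto e^{\zeta p_i}t_i$ on $Z_\tau$ preserves $\Psi'_\tau$, so its orbits are the leaves. Therefore
\begin{equation}\label{edge}
\chi_j(p)=0\ \hbox{ for all }j,\qquad\chi(p)=0\ \hbox{ for all $\chi$ trivial on $T\cap N_\tau$.}
\end{equation}
In the variables $z_i=\log t_i-p_i\log t_0$, the map $\Psi_\sigma$ thus takes the form
$$\Theta(t_0,z,y)=\Big(e^{-\sum d(E_i)z_i}f(t_0,0,y)\ ,\ \sum_{i\geq1}v_iz_i+g(t_0,0,y)\Big).$$
This is holomorphic across $t_0=0$, and $\Psi_\tau=\Theta(0,z,y)$. The map $\Theta$ has rank $\leq e-1$ everywhere, and its restriction to $t_0=0$ has generic rank $e-1$. By the constant rank theorem, the images of $\Psi_\sigma$ and $\Psi_\tau$ share an open piece. The claim follows.

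\smallskip
Let $N$ be the sum of the $N_\sigma$ over all vertices and edges of $\Gamma_0$. Since $\Gamma_0$ is connected, each of the corresponding spaces $F_\sigma$ contains $\Phi(\Lie N)$. The image of $d\Psi_\sigma$ has dimension $e-1$, contains $0\times F_\sigma$, and has a first projection of dimension $k$. This proves (i).

\smallskip
At a vertex $\sigma$, the map $\Psi'_\sigma$ is an immersion on the torus fibers. So the leaves project to curves in $E_\sigma$, along which $\omega_{FS}$, $\omega_L$ and $\omega_{L_N}$ all vanish. Hence $E_\sigma\cdot P\cdot L_N=0$, and Lemma 7.(i) gives $\gamma\cdot L_N=0$. Finally, a character $\chi$ trivial on $T\cap N$ is constant on $\Gamma_0$, by (\ref{edge}). So one of the functions $|\chi|\pm\chi$ vanishes on $\Gamma_0$. As $[\chi]\equiv0$, Lemma 7.(ii) gives $\gamma\cdot M_\chi=0$. \qed

\subsection{End of proof of Proposition 1}

Let $\NN_N=L_N+\sum M_\chi$, where $\chi$ runs through a basis of the characters trivial on $T\cap N$. This is the inverse image of an ample class on a compactification of $S/N$. By Lemma 8.(ii), $\gamma\cdot(\NN+\NN_N)=0$. Applying Lemma 2.(ii) to the enlarged datum, we get $(\NN+\NN_N)^e=0$.

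\smallskip
Let $j$ be the dimension of the image of $Z$ in $S/N$. Then $\NN_N^j\cdot\NN^{e-j}=0$. So $j<e$, and the components of the very general fibers of $Z\to S/N$ have volume $0$. If $j>0$, the induction applies.

\smallskip
If $j=0$, Lemma 4 provides a subspace $\Lambda$. At a general point of $Z$, the germ considered in Lemma 1 has dimension at least $e-k\geq1$. By Lemma 8.(i),
$$\dim\Lambda-(e-k)\leq\dim W+\dim N-\dim\Phi(\Lie N)-1<\dim W+\dim\ker\Phi=\dim\dd .$$
Hence $\mu<\dim\dd$ on $Z$. This proves Proposition 1, and with it Theorem 1. \qed

\section{Proof of Theorem 2}

\subsection{Small relations}

Let $x\in G(\QQ)$ and $d_x=[K(x):K]$. We call a quantity {\it small} if it is at most $c\,(d_x(1+h(x)))^{c}$, for a constant $c$ independent of $x$.

\smallskip
We use the following result of Masser. Given a bounded number of points of small height in $A(K(x))$ or in $\G_m(K(x))$, their group of relations over $\Z$ is generated by vectors of small norm. This is \cite{Ma2}, Theorems A and $\G_m$, combined with the polynomial bounds for torsion and for the least non-zero height (\cite{Ma1} for $A$, Dobrowolski's theorem for $\G_m$). Recall also that for an integer matrix of bounded size with small entries, the kernel has a small basis, and the torsion of the cokernel has small order.

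\st{Lemma 9}{let $x$ be regular, and let $H=G_x^0$. Then $[G_x:H]$ and $\exp h(H\cap U)$ are small, and the lattice $\Omega\cap\Lie H$ has a basis of small norm.}

\pf Let $a$ be the image of $x$ in $A$, and let $B$ be the image of $H$. Apply Masser's result to the images of $a$ under a basis of $End(A)$. We get small generators $\alpha_i$ of the annihilator of $a$. With $\dagger$ the Rosati involution, a fixed multiple $\alpha$ of $\sum\alpha_i^\dagger\alpha_i$ is then a small semi-simple endomorphism such that $\alpha(a)=0$ and $(\ker\alpha)^0=B$. So $m_1a\in B$ for a small $m_1\geq1$. The kernel of $H^1(A,{\cal O})\to H^1(B,{\cal O})$ is the image of $\alpha^*$. By (F2), this gives the bound for $h(H\cap U)$.

\smallskip
Let $S_B$ be the inverse image of $B$ in $S$. Its period lattice has a small basis. A character $\chi$ of $T$ extends to $S_B$ if and only if the class $q_\chi\in\hat A(K)$ of $S_\chi$ is trivial on $B$. The extension $\tilde\chi$ is then unique, and so is defined over $K$. Write the characteristic polynomial of $\alpha$ as $t^iQ(t)$ with $Q(0)\neq0$. The small endomorphism $\beta=Q(\alpha)$ has image $B$, and acts on $B$ as $Q(0)$. If $\chi$ extends, then $\beta^*q_\chi=0$. Conversely, this equation implies that $Q(0)\chi$ extends. It is a linear system in $\chi$ with small coefficients, in a fixed finitely generated group. So there are small characters $\chi_i$ whose extensions generate a subgroup of finite index in $Hom(S_B,\G_m)$.

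\smallskip
The numbers $\tilde\chi_i(m_1\pi(x))\in K(x)^*$ have height $\frac12m_1\hat h_{\chi_i}(x)$, which is small. Their multiplicative relations give small characters $\tilde\theta_j$ of $S_B$ which kill $m_1\pi(x)$, and whose common kernel has identity component $\pi(H)$. On the period lattice of $S_B$, the character $\tilde\theta_j$ induces the integral form $\ell_{\theta_j}/2\pi i$, of small norm. So this common kernel has a small number $m_2$ of components, and its period lattice has a small basis. This lattice identifies with $\Omega\cap\Lie H$. Finally, $m_1m_2x$ lies in $G_x\cap\pi^{-1}(\pi(H))=H$. \qed

\subsection{The $o$-minimal count}

\st{Proposition 2}{for each $\epsilon>0$, there is a number $C_\epsilon$ with the following property. Let $H$ be a connected algebraic subgroup of $G$, and let ${\cal B}\geq1$ bound both an integer $m\geq 1$ and the norms of a basis of $\Omega\cap\Lie H$. Let $\Xi$ be a set of more than $C_\epsilon{\cal B}^\epsilon$ points $x\in X(\C)$ with $mx\in H$. Then some point of $\Xi$ lies on an irreducible $Y\subset X_\C$ of positive dimension such that
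$$\dim J_Y-\dim(J_Y\cap H)\leq\dim Y .$$}

\pf Let ${\cal F}\subset\Lie G(\C)$ be the set of vectors whose first component in (\ref{dec}) lies in a fixed fundamental parallelotope of $\Omega$. The restriction of $\exp$ to $\cal F$ is definable in $\R_{an,\exp}$. As $\mathfrak h$ runs through the subspaces of $\Lie G(\C)$, the sets
$${\cal S}_{\mathfrak h}=\{(y,v)\in\Omega_\R\times{\cal F}\ :\ \exp v\in X,\ v-y\in\mathfrak h\}$$
form a definable family. Take $\mathfrak h=\Lie H$. Each $x\in\Xi$ has a logarithm $v\in{\cal F}$, and $v-y\in\mathfrak h$ for some $y\in\frac1m\Omega$. Changing $y$ by a period of $H$, we can assume that $y$ has norm $\ll{\cal B}$, and hence height $\ll{\cal B}^2$.

\smallskip
We apply \cite{HP}, Corollary 7.2. For $C_\epsilon$ large enough, it provides a continuous path $(y(t),v(t))$, $t\in[0,1]$, in ${\cal S}_{\mathfrak h}$, analytic on $]0,1[$, such that $y$ is semi-algebraic, $v$ is not constant, and $\exp v(0)\in\Xi$. Let $Y$ be the Zariski closure of the path $\exp v(t)$. Let $J=J_Y$, and let $J^\natural$ be the closure of the torsion of $J$.

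\smallskip
Since $y(t)\in\Omega_\R$, the third component of $v(t)$ in (\ref{dec}) lies in $H\cap U$. The first two components of a vector of $\Lie J$ lie in $\Lie J^\natural$. Hence $J=J^\natural+(J\cap H\cap U)$, so $\Lie J$ and $\Lie J^\natural$ have the same image in $\mathfrak q=\Lie G/\mathfrak h$.

\smallskip
View $\mathfrak q$ as a vector group. Let $\cal K$ be the complexification of a non constant germ of the path $(\exp v(t),y(t))$ in $G\times\mathfrak q$. Its Zariski closure $Y'$ has dimension $\leq\dim Y+1$. The group $J_{Y'}$ maps onto $J$ with a vector kernel, so it contains $J^\natural\times0$. The linear map $(v,y)\mapsto v-y\in\mathfrak q$ is constant on $\cal K$. By (Ax), the image of $\Lie J^\natural$ in $\mathfrak q$ has dimension at most $\dim Y'-1\leq\dim Y$. \qed

\subsection{Conclusion}

Let $x\in X(\QQ)$ be regular, with $\dim G_x\leq\mu(x)$. Theorem 1 and Lemma 9 give $h(x)\ll\log(2d_x(1+h(x)))$, and therefore $h(x)\ll\log(2d_x)$. This is the first assertion of Theorem 2. All small quantities are now bounded by a fixed power of $2d_x$.

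\smallskip
Assume further that $\dim G_x<\mu(x)$. Let $H=G_x^0$ and $m=[G_x:H]$. By (F3), the $d_x$ conjugates of $x$ over $K$ all have their $m$-th multiple in $H$. By Lemma 1, $\mu$ takes the same value at each of them. If $d_x$ is large, Proposition 2 with a small enough $\epsilon$ gives a variety $Y$ through one of them such that $\dim J_Y-\dim Y\leq\dim H$. This contradicts $\dim H<\mu(x)$. So $d_x$ and $h(x)$ are bounded, and Northcott's theorem completes the proof of Theorem 2. \qed

\subsection{Further comments}

\noindent
{\bf Remark 1} (the case left open) : we expect that for any $G$, and any $X$ lying in no proper algebraic subgroup, the regular points of $X\cap G^{[\dim X+1]}$ are not Zariski dense in $X$. Theorems 2 and 3 prove this unless $X^{oa}$ is empty, $\dim X\geq2$, and the special subgroups cut out infinitely many subspaces on $U$. We have no proof when these three conditions hold together.

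\medskip\noindent
{\bf Remark 2} (on differential Galois groups) : let $C/\QQ$ be a smooth projective curve of genus $g\geq1$ whose Jacobian has endomorphism ring $\Z$. Let $G$ be the $n$-th power of the universal extension of this Jacobian. A point $x$ of $G$ is an $n$-tuple of line bundles with connection on $C$. The differential Galois group of their direct sum has codimension $r$ in $\G_m^n$, where $r$ is the rank of their group of tensor relations. The point $x$ is regular when the relations between the underlying line bundles have the same rank. By Theorem 2, only finitely many regular points of $X^{oa}$ satisfy $r>\dim X/2g$.

\section{Appendix : Zilber-Pink with an additive part}

We here prove Parts (a) and (b) of Theorem 3.

\subsection{Curves}

All special subvarieties lie in $S^\natural$, so we may assume that $G$ is special. Then $\pi(X)$ lies in no proper algebraic subgroup of $S$. If $\pi(X)$ is a point, then $X\cap G^{[2]}$ is empty. Otherwise, we apply \cite{BKS}, Theorem 1.1, which is (ZP) for curves. It shows that only finitely many $x\in X$ have $\pi(x)\in S^{[2]}$.

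\smallskip
Let $x$ be any other point of $X$ lying on a torsion translate of a special subgroup $H$ of codimension $\geq2$. Then $\pi(H)=\pi(G^0_x)$ has codimension 1. By (F1), $H=G_x^0$, so $x$ is regular. The group $G/H$ is special, has dimension $\geq 2$, and has a semi-abelian quotient of dimension 1. It is therefore the universal extension $\tilde E$ of an elliptic curve $E$. The group $J_X$ maps onto $E$, since otherwise $X$ would map to a torsion point of $E$. Hence $J_X$ maps onto $\tilde E$.

\smallskip
It follows that the image of $X$ in $V_{H\cap U}$ lies in no complete subvariety, so $D_{H\cap U}$ has positive degree on $X$. Now run the argument of \S 2.2 for a sequence of such points, with $H_n=G_{x_n}$. If $\dim Z>0$, then $Z=X$. The degree of $D_W$ on $X$ equals that of $D_{W_n}$ for almost all $n$, so $\vol(Z)>0$. Thus the bound of Theorem 1 holds for these points. As in \S 4.3, we get $h(x)\ll\log(2d_x)$. For large $d_x$, Proposition 2 would give $Y=X$ and $2=\dim J_X-\dim(J_X\cap H)\leq1$. So $d_x$ and $h(x)$ are bounded, which proves (a). \qed

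\subsection{Finitely many additive parts}

Under hypothesis (b), we may restrict to the special subgroups $H$ with a given $W=H\cap U$. Dividing by $W$ preserves their codimensions and does not increase $\dim X$. It therefore suffices to prove the following statement, which holds for every $G$.

\st{Proposition 3}{let $X$ lie in no proper algebraic subgroup of $G$. The points of $X$ lying on torsion translates of semi-abelian subvarieties of $G$ of codimension $>\dim X$ are not Zariski dense in $X$.}

\pf The statement is trivial when $X$ is a point. We argue by induction on $\dim G$. Suppose that $(x_n)$ is a generic sequence of such points, with semi-abelian subvarieties $H_n$. These lie in the largest semi-abelian subvariety $G^{sa}$ of $G$, which meets $U$ trivially.

\step{5.2.1. A difference equation}

By a theorem of Serre (see \cite{Wi}, Th\'eor\`eme 3), the Galois action on the torsion of an abelian variety over $K$ contains all the $c$-th powers in $\hat\Z^*$, for some $c\geq1$. Apply this to the product of $A$ with an elliptic curve. We get $\sigma\in Gal(\QQ/K)$ acting as $3^c$ on the $2$-primary torsion and as $2^c$ on the odd torsion. By the Weil pairing, it acts on the corresponding roots of unity as $9^c$ and $4^c$. Set
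$$F(t)=(t-2^c)(t-3^c)(t-4^c)(t-9^c).$$
Then $F(\sigma)$ kills the torsion of $G$, so $F(\sigma)x_n\in G^{sa}$.

\smallskip
By a diagonal extraction, we may assume that for each $m$, the points $(x_n,\sigma x_n,\dots,\sigma^mx_n)$ eventually form a generic sequence in an irreducible $X_m\subset G^{m+1}$. Let $S_m\subset S^{m+1}$ be the semi-abelian variety underlying the smallest torsion coset which contains $\pi(X_m)$. By (F3), forgetting either the first or the last coordinate maps $S_m$ onto $S_{m-1}$. Hence the identity components of the groups $\{s\in S:(0,\dots,0,s)\in S_m\}$ decrease with $m$. Since $F$ is monic of degree 4, they lie in $\pi(G^{sa})$ for $m\geq4$. So they are eventually equal to $\pi(N)$, for a semi-abelian subvariety $N$ of $G^{sa}$.

\step{5.2.2. The case $N\neq0$}

Let $X'$ be the closure of the image of $X$ in $G/N$. For large $m$, the first $m$ coordinates of a point of $X_m$ determine the last one modulo $G^{sa}$. They also determine it modulo $N+U$, up to finitely many choices. As $G^{sa}\cap(N+U)=N$, we deduce that
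$$\dim X_m\leq m(\dim X-\dim X')+O(1).$$
We may assume that $r=\dim N-\dim(N\cap H_n)$ is constant. Filtering by the coordinates shows that $S_m\cap\pi(H_n)^{m+1}$ has codimension $\geq mr$ in $S_m$. Our generic sequence in $\pi(X_m)$ lies on torsion translates of these groups. By (ZP) for $S_m$, we get $mr\leq\dim X_m$. Letting $m$ grow gives $r\leq\dim X-\dim X'$.

\smallskip
The image of $H_n$ in $G/N$ is semi-abelian, of codimension $\codim H_n-r>\dim X'$. If $N\neq0$, this contradicts the induction hypothesis.

\step{5.2.3. The case $N=0$}

For large $m$, the two projections $S_{m+1}\to S_m$ are now isogenies. They define an element of $End(S_m)\otimes\Q$, defined over $K$, which acts on our sequence as $\sigma$ does, modulo torsion. This element is a root of a non-zero polynomial $Q\in\Z[t]$. So $F(\sigma)Q(\sigma)x_n$ lies in $U\cap G^{sa}=0$ for large $n$. Each $x_n$ is also fixed by some power of $\sigma$. Hence there is an $l\geq1$, independent of $n$, such that $(\sigma^l-1)x_n$ is torsion. We replace $\sigma$ by $\sigma^l$ and $c$ by $cl$.

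\smallskip
Then $y_n=F(\sigma)x_n\in G^{sa}$ is fixed by $\sigma$, and $\tau_n=F(1)x_n-y_n$ is torsion. On $\underline\tau_n=(\tau_n,\dots,\sigma^3\tau_n)\in G^4$, the automorphism $\sigma$ acts through the companion matrix $\beta$ of $F$. We may assume that $(y_n,\underline\tau_n)$ is generic in an irreducible $Z\subset G\times G^4$. Let $Y$ and $C$ be the closures of the two projections of $Z$.

\smallskip
Some power of $\sigma$ fixes $Z$, so the same power of $(1,\beta)$ maps $Z$ into itself. Each point $(y_n,\underline\tau_n)$ is fixed by a further power. The eigenvalues of $\beta$ are $>1$, so the tangent space of $Z$ at this point is the sum of a subspace of $\Lie G\times0$ and a subspace of $0\times\Lie G^4$. By genericity, $\dim Z=\dim Y+\dim C$. Thus $Z=Y\times C$.

\smallskip
By Hindry's theorem \cite{Hi}, an irreducible subvariety of a commutative algebraic group with a dense set of torsion points is a torsion coset. This applies to $C$. So $F(1)X$ is the closure of $Y+\tau+J$, for a torsion point $\tau$ and a connected algebraic subgroup $J$. In particular, it is stable under $J$. The same theorem shows that $X$ dominates $G/G^{sa}$, in which the $x_n$ become torsion. As $Y\subset G^{sa}$, we get $J+G^{sa}=G$. So $G/J$ is semi-abelian, and $J$ contains $U$. Therefore
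$$\dim\pi(X)=\dim X-\dim U<\codim_S\pi(H_n).$$
This contradicts (ZP) for $S$. Proposition 3 is proved, and so is Theorem 3. \qed

\bigskip\noindent
{\it AMS Classification} : 11G50, 14L10, 14K12, 14C17, 11U09

\medskip\noindent
{\it Key words} : commutative algebraic groups, vector extensions, bounded height, Ax's theorem, $o$-minimality, Zilber-Pink conjecture.

\end{document}
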